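\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Qb}{\overline{\Q}}
\renewcommand{\O}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\q}{\mathfrak q}
\newcommand{\QQ}{\mathfrak Q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Sh}{\mathfrak S}
\newcommand{\e}{\mathbf e}
\newcommand{\bu}{\mathbf u}
\newcommand{\bH}{\mathbf H}
\newcommand{\Nm}{\mathbf N}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\db}{\overline\partial}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
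\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nrd}{Nrd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{The Rubin--Stark conjecture for ring class fields of CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a CM field of degree $2d\geq4$. We prove the rank $d$ Rubin--Stark conjecture for ring class extensions $H/K$ at every prime $p\nmid 6\operatorname{disc}(K)$, with a mild condition on the set $S$ when $p$ divides $[H:K]$. The prime $p$ may divide the conductor and need not be ordinary. The proof realizes the motivic action on coherent cohomology of Hilbert modular varieties, for CM forms of weight one, both over $\C$ and by derived Hecke operators. This expresses the tame regulators of the Rubin--Stark element as cup products of integral classes.
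\end{abstract}

\maketitle

\section{Introduction}

Cyclotomic and elliptic units have two basic properties: their logarithms are derivatives of $L$-functions, and they are integral throughout a tower of fields. Stark \cite{St,Ta} and Rubin \cite{Ru} predict that exterior powers of unit groups contain such elements over every number field. For archimedean regulators, the known cases are essentially those which reduce to the two classical constructions or to the class number formula \cite{Ru,Bu,Z3}, apart from the recent rank one work of Radchenko--Wheeler \cite{RW} on real quadratic fields. Over a CM field of degree at least four, the classical method fails at the first step, since Hilbert modular varieties carry no modular units.

The same units occur in a second set of conjectures. Following Venkatesh \cite{Ve}, Prasanna--Venkatesh \cite{PV}, and Harris--Venkatesh \cite{HV}, Horawa \cite{Ho} proposed that the dual of a group of Stark units acts on the coherent cohomology of a Hilbert modular variety in parallel weight one. The action should be given by partial complex conjugation over $\C$ and by derived Hecke operators modulo $p^n$. He showed that its rationality in top degree amounts to Stark's conjecture, and asked about the relation with Rubin's integral refinement. For CM forms on modular curves, the conjecture of Harris--Venkatesh is proved in \cite{DHRV,Le,Z1} and compared with Stark's in \cite{Z2}, with elliptic units as an input.

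In this paper, we construct the action for CM forms over any totally real field and deduce the integrality predicted by Rubin. We need some notation to state the result.

Let $F$ be totally real of degree $d\geq2$ and let $K/F$ be a CM extension, with absolute discriminants $D_F$ and $D_K$. A \emph{ring class extension} is a finite abelian extension $H/K$ whose Artin map is trivial on the ideles of $F$. Let $G=\Gal(H/K)$. Let $S$ be a finite set of places of $K$ containing the archimedean places, the ramified places, and at least one finite place. Let $T$ be a finite set of primes disjoint from $S$ such that the group $U_{S,T}$ of $S$-units of $H$ congruent to $1$ above $T$ is torsion-free. Fix places $w_1,\dots,w_d$ of $\Qb$ above the archimedean places of $K$. The \emph{Rubin--Stark element}
\[
\varepsilon_{S,T}\in\C\otimes\textstyle\bigwedge^d_{\Z[G]}U_{S,T}
\]
is supported on the characters $\psi$ for which $L_S(s,\psi)$ has order exactly $d$ at $s=0$, and is sent by $u_1\wedge\dots\wedge u_d\mapsto\det(-\sum_\sigma\log|\sigma u_i|_{w_j}\sigma^{-1})$ to $\lim_{s\to0}s^{-d}\sum_\psi L_{S,T}(s,\psi^{-1})e_\psi$. Here $|z|_w=z\overline z$.

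\begin{conjecture}[{\cite[Conjecture B$'$]{Ru}}]\label{conj:RS}
For all $\varphi_1,\dots,\varphi_d\in\Hom_G(U_{S,T},\Z[G])$, we have $(\varphi_1\wedge\dots\wedge\varphi_d)(\varepsilon_{S,T})\in\Z[G]$.
\end{conjecture}

We say that the conjecture holds \emph{at $p$} if these values lie in $\Z_{(p)}[G]$.

\begin{theorem}\label{thm:A}
Let $H/K$ be a ring class extension. Then $\varepsilon_{S,T}$ is rational. Let $p\nmid6D_K$.
\begin{enumerate}
\item Suppose that $S$ contains the primes above $p$, and a prime $\fl\nmid p$ which splits in every quadratic subextension of $H/K$. Then Conjecture~\ref{conj:RS} holds at $p$.
\item If $p\nmid[H:K]$, it holds at $p$ for every $S$.
\item For every $S$, it holds on each component of $\Z_p[G]$ which contains no character of order at most two.
\end{enumerate}
\end{theorem}

When $[H:K]$ is odd, any $\fl\nmid p$ will do in (1). Applied to the layers of the anticyclotomic $\Z_p^d$-extension, part (1) gives an integral norm-compatible system of rank $d$, the analogue of elliptic units.

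We do not treat primes dividing $6D_K$, other abelian extensions of $K$, or the cases of Rubin's conjecture whose regulator involves finite places.

{\bf The motivic action.} Let $\psi$ be a character of $G$ with $\psi^2\neq1$ and let $U_\psi$ be the $\psi$-part of $\O_H^\times\otimes\Qb$. This is the Stark unit group of a CM form of parallel weight one. The multiplicity space $\Lambda$ of that form in coherent cohomology is a graded $\Qb$-vector space, and partial complex conjugation identifies $\Lambda_\C$ with an exterior algebra on classes $\e_1,\dots,\e_d$. A sequence $\lambda$ of Taylor--Wiles primes inert in $K$ defines, in the limit, a discrete logarithm $\log_\lambda\colon H^\times\to\Z_p$ and a derived Hecke operator $D_\lambda$. We fix an isomorphism $\C\cong\Qb_p$.

\begin{theorem}[Theorems~\ref{thm:unit} and \ref{thm:wedge}]\label{thm:B}
Given $d$ such sequences $\lambda_k$ with distinct primes, there is a $\Qb$-linear isomorphism $U_\psi^\vee\cong\Lambda^1$ such that, up to roots of unity:
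\begin{enumerate}
\item $\log|\cdot|_{w_j}$ corresponds to $\e_j$,
\item $D_{\lambda_k}$ acts in every degree as exterior multiplication by $2\log_{\lambda_k}$.
\end{enumerate}
\end{theorem}

In top degree, part (1) relates the archimedean regulator to a Petersson product, hence to the $L$-value. Part (2) relates the tame regulator to a cup product of $d$ Shimura classes with a theta series. That cup product is integral, and Theorem~\ref{thm:A} follows from the resulting formula~\eqref{eq:final}. Since we pass to a limit of congruences, the auxiliary constructions are allowed to have denominators, provided these are bounded independently of the Taylor--Wiles primes.

{\bf Method.} In degree one, the units are values of rational functions at CM points of a Shimura curve ramified at the Taylor--Wiles primes. Their archimedean and tame logarithms come from two parallel computations of local heights, in the setting of \cite{YZZ}. Over $\Q$, the link between CM values and mock modular forms of weight one is due to Duke--Li, Ehlen, and Viazovska \cite{DL,Eh,Vi}. See also \cite{Li} for Hilbert modular forms and \cite{Da} for Mumford curves.

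To reach higher degrees, we construct operators of degree $-1$ from a theta kernel on a large orthogonal Shimura variety. The kernel is a coherent variant of those of Kudla--Millson \cite{KM} and Borcherds \cite{Bo}, and enlarging the quadratic space is Borcherds' embedding trick. The main difficulty is to commute these operators with derived Hecke operators, because we have no bound on torsion at Taylor--Wiles level. We reduce to a fixed level by a computation in the Iwahori--Hecke algebra, in the spirit of \cite{TV,Ve}.

The contents of the sections are as follows:
\begin{itemize}
\item Section~\ref{sec:stark} reduces Theorem~\ref{thm:A} to a statement about tame regulators.
\item Section~\ref{sec:coh} recalls the two kinds of operators on coherent cohomology.
\item Section~\ref{sec:one} constructs the units.
\item Section~\ref{sec:kernel} constructs the operators of degree $-1$.
\item Section~\ref{sec:higher} determines the derived Hecke action in all degrees.
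\item Section~\ref{sec:top} computes the action in top degree and completes the proof.
\end{itemize}
Section~\ref{sec:one} is independent of Sections~\ref{sec:kernel} and~\ref{sec:higher}.

\section{Stark units and tame regulators}\label{sec:stark}

In this section we reduce Theorem~\ref{thm:A} to Theorem~\ref{thm:tame}. Throughout the paper, $p\nmid6D_K$, the isomorphism $\C\cong\Qb_p$ is arbitrary, $N=N_{K/F}$, and $\Nm$ is the absolute norm. Units are written additively.

\subsection{Regulators}
Let $U=\O_H^\times$. For $\psi\neq1$, the eigenspace $U_\psi$ has a basis $u_1,\dots,u_d$. Given $\varphi=(\varphi_1,\dots,\varphi_d)$ with $\varphi_k\in\Hom(U,\Z_p)$, define
\begin{equation}
\mu_S(\varphi)=\sum_{\psi^2\neq1}L_S^*(\psi)\,\frac{\det(\varphi_k(u_i))}{\det(-\log|u_i|_{w_j})}\,e_\psi,\qquad L_S^*(\psi)=\lim_{s\to0}s^{-d}L_S(s,\psi^{-1}).
\end{equation}
Away from the characters of order at most two, this is the value on $\varepsilon_S=\varepsilon_{S,\emptyset}$ of the wedge of the maps $u\mapsto\sum_\sigma\varphi_k(\sigma u)\sigma^{-1}$. It is $\Z_p[G]$-multilinear in $\varphi$ and compatible with passing to subfields. Adding an unramified prime $\fl$ to $S$ multiplies it by $1-\mathrm{Frob}_\fl^{-1}$. Let $I\subseteq\Z_p[G]$ be the ideal generated by the elements $\sigma^2-1$.

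Every element of $\Gal(H/F)\setminus G$ is an involution which inverts $G$. Since $F(\mu_p)/F$ is cyclic of degree $p-1>2$ and totally ramified at $p$, we have $\mu_p\not\subset H$ and $K\not\subset F(\mu_{p^\infty})$. In particular, every homomorphism $U\to\Z_p$ extends to the units of any larger ring class extension.

\subsection{Taylor--Wiles places}
We take limits of primes along an ultrafilter, as in \cite{Sw}. Fix a non-principal ultrafilter on the positive integers $n$. Statements depending on $n$ are asserted on a set belonging to it. Thus a quantity with finitely many possible values may be assumed independent of $n$.

\begin{definition}
A \emph{Taylor--Wiles place} $\lambda$ consists, for each $n$, of:
\begin{enumerate}
\item a prime $\q=\q_n$ of $F$, inert in $K$, with $\Nm\q\equiv1\pmod{p^n}$,
\item a place $\lambda_n$ of $\Qb$ above $\q$,
\item a surjection $\log\colon(\O_F/\q)^\times\to\Z/p^n$ which kills $\O_F^\times$.
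\end{enumerate}
\end{definition}

We extend $\log$ to $F_\q^\times$ by sending a uniformizer $\varpi_\q$ to $0$. The completion of $H$ at $\lambda_n$ is $K_\q$, so the maps $\log\circ N$ have a limit $\log_\lambda\colon H^\times\to\Z_p$. When several Taylor--Wiles places occur together, their primes are assumed distinct.

\begin{lemma}\label{lem:cheb}
The $\Z_p$-span of the $\log_\lambda$ contains $I^2\Hom(U,\Z_p)$.
\end{lemma}
\begin{proof}
Choose $r\in\Gal(H(\mu_{p^\infty})/F)$ non-trivial on $K$ and trivial on $\mu_{p^\infty}$. Suppose $\varphi\colon U\to\Z_p$ is $r$-invariant and kills $\O_F^\times$. As $p$ is odd, a primitive $p^n$th root of unity $\zeta$ identifies the Galois group of $H(\mu_{p^n},U^{1/p^n})/H(\mu_{p^n})$ with $\Hom(U,\Z/p^n)$. Let $\kappa$ correspond to $\varphi/2$, lift $r$ to an involution, and choose $\lambda_n$ with Frobenius $r\kappa$ over $F$. Its Frobenius over $K$ is $\kappa^2$, so $N(u)^{(\Nm\q-1)/p^n}\equiv\zeta^{\varphi(u)}$. Hence $\varphi=\log_\lambda$.

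The same applies to the conjugate $\sigma^2r$ of $r$. Any $\varphi\in I\Hom(U,\Z_p)$ kills $\O_F^\times$, so the span contains
\[
(\varphi+\varphi\circ\sigma^2r)-(\varphi+\varphi\circ r)=((\sigma^2-1)\varphi)\circ r.
\]
Composition with $r$ preserves $I^2\Hom(U,\Z_p)$, so the lemma follows.
\end{proof}

Let $\widehat F,\widehat K$ be the rings of finite adeles. For an ideal $\mathfrak c$ of $\O_F$, let $\O_{\mathfrak c}=\O_F+\mathfrak c\O_K$, and let $H_{\mathfrak c}/K$ be the extension with group $\widehat K^\times/K^\times\widehat F^\times\widehat\O_{\mathfrak c}^\times$.

\begin{theorem}\label{thm:tame}
Let $H=H_{\mathfrak c}$, let $S$ be the set of places dividing $\mathfrak c\infty$, and let $\lambda_1,\dots,\lambda_d$ be Taylor--Wiles places. For each $\sigma\in G$ there is $\beta\in\Z_p[G]$ such that
\[
\psi(\beta)=(\psi(\sigma)^{-2}-1)\,\psi\big(\mu_S(\log_{\lambda_1},\dots,\log_{\lambda_d})\big)\quad\text{whenever }\psi^2\neq1.
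\]
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:A}, assuming Theorem~\ref{thm:tame}}
Every $H$ lies in some $H_{\mathfrak c}$ with $\mathfrak c$ supported on the ramified primes. The ideal $I$ kills the characters of order at most two. Hence Lemma~\ref{lem:cheb} and Theorem~\ref{thm:tame} give, for all $H$, $S$, and $\varphi$,
\begin{equation}\label{eq:Ipower}
I^{2d+2}\mu_S(\varphi)\subseteq\Z_p[G].
\end{equation}
If $\varphi$ is $\Z$-valued, the coefficients of $\mu_S(\varphi)$ are complex numbers which lie in $\Q_p$ under every isomorphism $\C\cong\Qb_p$, for almost all $p$. They are therefore algebraic, and rational by Chebotarev's theorem. Conjecture~\ref{conj:RS} is known when $[H:K]\leq2$ \cite[\S3]{Ru}, so $\varepsilon_{S,T}$ is rational.

Next, $p$-integrality of $\varepsilon_S$ implies that of $\varepsilon_{S,T}$, on any component of $\Z_p[G]$. Indeed, adding a prime $\mathfrak t$ to $T$ multiplies the element by $\delta=1-\Nm\mathfrak t\cdot\mathrm{Frob}_{\mathfrak t}^{-1}$. It replaces the lattice $\mathcal U=U_{S,T}\otimes\Z_p$ by the kernel $\mathcal U'$ of a map $\mathcal U\to\Z_p[G]/\delta$. This map lifts to $\pi\colon\mathcal U\to\Z_p[G]$, and $(1,\pi/\delta)$ embeds $\mathcal U'$ in $\mathcal U\oplus\Z_p[G]$ with torsion-free cokernel. So each equivariant functional on $\mathcal U'$ is the sum of one on $\mathcal U$ and a multiple of $\pi/\delta$. The latter occurs at most once in a wedge product, which proves the claim.

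Part (3) now follows from \eqref{eq:Ipower}, because $I$ is the unit ideal on the components in question. If $p\nmid|G|$, each remaining component comes from a subextension of degree at most two, and (2) follows.

For (1), let $K_\infty/K$ be the anticyclotomic $\Z_p^d$-extension and $\mathcal G=\Gal(HK_\infty/K)$. Extend $\varphi$ to the units of $HK_\infty$. Then $\mu_S(\varphi)$ becomes a distribution $\mu$ on $\mathcal G$ with $I^{2d+2}\mu\subseteq\Z_p[[\mathcal G]]$. Since $d\geq2$, the ideal $I^{2d+2}$ contains a regular sequence $a_1,a_2$. From $a_2(a_1\mu)=a_1(a_2\mu)$ we get a measure $\mu'$ with $a_1\mu=a_1\mu'$, and then $I^{2d+2}(\mu-\mu')=0$. Hence $\mu-\mu'$ is supported on the characters $\psi$ with $\psi^2=1$. In particular, $I\mu$ consists of measures; this used only that $S$ contains the primes above $p$.

Fix $\psi$ with $\psi^2=1$, cutting out a field $H_\psi$, and push forward to $\Gal(H_\psi K_\infty/K)$. There $\fl$ is unramified and its Frobenius is a square. So $\mu=(1-\mathrm{Frob}_\fl^{-1})\mu_{S\setminus\{\fl\}}(\varphi)$ is a measure on this quotient. A measure supported on finitely many characters is zero, so $\psi(\mu-\mu')=0$. Thus $\mu=\mu'$. Finally, our hypotheses make $L_S(s,\psi)$ vanish to order greater than $d$ when $\psi^2=1$, so $\mu$ accounts for all of $\varepsilon_S$.\qed

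\section{Coherent cohomology and derived Hecke operators}\label{sec:coh}

This section fixes the normalizations of the two actions and of the CM forms.

\subsection{Partial complex conjugation}
Let $Y=\GL_2(F)\backslash(\C\setminus\R)^d\times\GL_2(\widehat F)/\K$, let $X$ be its minimal compactification, and let $\omega$ be the Hodge bundle. We take $\K\subseteq\GL_2(\widehat\O_F)$ neat, with $\det\K\cap F_+^\times=(\K\cap F^\times)^2$. By Chevalley's theorem on units, this can be arranged by shrinking $\K$ at auxiliary primes. The components are then quotients of $\mathcal H^d$ by subgroups of $\SL_2(F)$, and we write $Y^\circ\subset X^\circ$ for the identity component. We impose the same condition on levels of Shimura curves. Write $y_j=\operatorname{Im}\tau_j$ and $q^t=e^{2\pi i\sum t_j\tau_j}$. The notation $t\geq0$ means that $t$ is zero or totally positive.

Let $\Pi$ be cuspidal of parallel weight one. We view $f\in\Pi_f$ as a holomorphic function on $(\C\setminus\R)^d\times\GL_2(\widehat F)$. For $J\subseteq\{1,\dots,d\}$, let $\tau^J$ be obtained by conjugating the coordinates in $J$, and put
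\[
\omega_f^J=f(\tau^J,g)\bigwedge_{j\in J}\db\log y_j.
\]
By theorems of Harris and Su \cite{Har,Su} (see \cite[\S4.1]{Ho}), these classes give the whole $\Pi$-part of the cohomology of $\omega$. This part is the same for $X$ and for a toroidal compactification, with or without vanishing at the boundary. Thus it is $\Lambda\otimes\Pi_f$ for a graded $\Qb$-vector space $\Lambda$, and
\[
\Lambda_\C=\textstyle\bigwedge^*(\C\e_1\oplus\dots\oplus\C\e_d),\qquad\e_J\otimes f=[\omega_f^J].
\]
The trace of Serre duality on cuspidal classes of weight two is $\Tr(\xi)=\pm D_F^{-1/2}\int\xi\wedge d\tau_1\cdots d\tau_d$.

\subsection{Derived Hecke operators}
Let $\O$ be the ring of integers of a finite extension of $\Q_p$, large enough and independent of $n$. \emph{Bounded} torsion or denominators means bounded independently of $n$. We write $\approx$ for equality after multiplication by a bounded power of $p$, and we freely clear bounded denominators.

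Let $\Y\subset\X$ be the normalizations in $Y\subset X$ of the standard models over $\O$ of level prime to $p$. A modular form is integral on $\X^\circ$ if its expansions at the cusps $\gamma\infty$ are integral, where $\gamma$ runs over $\SL_2(\O_F)$ modulo the level at $p$ and is trivial modulo the rest of the level. This is the $q$-expansion principle applied to its characteristic polynomial.

Let $\pi_1,\pi_2\colon\X_0(\q)\to\X$ be the degeneracy maps, with $\pi_2^*f=f|\q$ the translate by $\operatorname{diag}(\varpi_\q^{-1},1)$. The character $\left(\begin{smallmatrix}a_1&*\\ *&a_2\end{smallmatrix}\right)\mapsto\log(a_1/a_2)$ defines the \emph{Shimura class} $\Sh\in H^1_{\text{\'et}}(\X_0(\q),\Z/p^n)$. The covering is \'etale at the cusps because $\log$ kills $\O_F^\times$. As in \cite{HV,Ho}, consider
\[
\pi_{1*}(\Sh\cup\pi_2^*(-))\colon H^k(\X,\omega/p^n)\to H^{k+1}(\X,\omega/p^n),
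\]
and the same operator for the cuspidal subsheaf. Modulo each fixed power of $p$ these are endomorphisms of a finite group, so they have a limit $D_\lambda$ on $H^*(\X,\omega)$.

The construction works for any system of normal projective models dominating these and compatible with Hecke correspondences away from $p$, and it commutes with pullback. Any two such systems are dominated by a third. So after inverting $p$, the operator $D_\lambda$ commutes with $\GL_2(\widehat F)$. It therefore acts on $\Lambda\otimes\Qb_p=\Lambda_\C$, with degree one.

\subsection{Theta series}
Let $\eta$ be the quadratic character of $K/F$ and $\widehat K^1$ the group of finite ideles of norm one. Let $\psi$ be a ring class character with $\psi^2\neq1$. Choose a finite order character $\chi$ of $\widehat K^\times/K^\times$ with $\chi(k/\overline k)=\psi(k)$. From now on $\Pi$ is the automorphic induction of $\chi^{-1}$. Its only non-trivial self-twist is $\eta$, and its Hecke eigenvalues at inert primes vanish.

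Let $a\in\widehat F^\times$ and let $\phi$ be a Schwartz function on $\widehat K$. Give $\widehat K^1/K^1$ volume one. By \cite[\S\S1, 12]{JL}, the function
\[
W(aN(k))=\chi(k)^{-1}\int_{\widehat K^1}\chi(h)\phi(h^{-1}k)\,dh,
\]
extended by zero, is the Kirillov function of a form $f=f_{a,\phi}\in\Pi_f$.

Let $\QQ$ be a product of distinct inert primes at which all the data are unramified. Suppose $b\in\widehat K^\times$ is such that $a'=aN(b)\varpi_\QQ$ lies in $F^\times$, and let $J$ be the set of places where $a'<0$. Comparing Fourier coefficients, with the Hasse norm theorem, gives
\begin{equation}\label{eq:theta}
\int_{\widehat K^1/K^1}\chi(h)\sum_{x\in K}\phi(h^{-1}bx)\,e^{2\pi i\operatorname{tr}(a'N(x)\tau^J)}\,dh=\chi(b)\,(f|\QQ)(\tau^J,1),\qquad\tau\in\mathcal H^d.
\end{equation}

If $\eta(a)=-1$ and $f\neq0$, then $\Lambda^1\otimes f$ injects into $H^1(X^\circ,\omega)$. Indeed, the characteristic function of $X^\circ$ is an average of characters of the determinant. Only $1$ and $\eta$ preserve $\Pi$, and multiplication by $\eta$ fixes each $\omega_f^{\{j\}}$ because of the support of $W$.

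\section{The action in degree one}\label{sec:one}

We now construct the units. Fix $H$ and Taylor--Wiles places $\lambda_1,\dots,\lambda_d$, with primes $\q_k$ depending on $n$, and put $\QQ=\q_1\cdots\q_d$.

\begin{theorem}\label{thm:unit}
There exist $a\in\widehat F^\times$ and, for each $n$, elements $b_{w_j},b_{\lambda_k}\in\widehat K^\times$ such that:
\begin{enumerate}
\item $aN(b_{w_j})\in F^\times$ is negative exactly at $j$, and $aN(b_{\lambda_k})\varpi_{\q_k}\in F_+^\times$,
\item for each character $\psi$ of $G$ with $\psi^2\neq1$ there is $\bu\in\Lambda^1\otimes U_\psi$ with
\[
\log|\bu|_{w_j}=\pm\chi(b_{w_j})\,\e_j,\qquad2\log_{\lambda_k}\bu=\pm\chi(b_{\lambda_k})\,D_{\lambda_k}(1).
\]
\end{enumerate}
The signs are independent of $\psi$.
\end{theorem}

Let $R\subset\O$ be the local ring of a large enough number field, and let $A_\psi$ be the $\psi$-eigenspace of $(H^\times/\mathrm{torsion})\otimes R$. It is a free $R$-module.

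An element of $A_\psi\otimes\Qb$ is determined by its logarithms at $w_1,\dots,w_d$. These determine the logarithms at all archimedean places, so by Baker's theorem it suffices to consider $\alpha\in H^\times$ of absolute value one everywhere. Such an $\alpha$ is inverted by every complex conjugation. Hence it is fixed by every $\sigma^2$ with $\sigma\in G$, and has no $\psi$-component.

Consequently only finitely many $\bu\in\Lambda^1\otimes A_\psi$ satisfy $\log|\bu|_{w_j}\in\pm\chi(\widehat K^\times)\e_j$ for all $j$. We call them \emph{candidates}. Let $\Sigma_\psi$ be the finite set of primes of $F$ above which some candidate has non-zero valuation. The character $\psi$ is trivial on the decomposition groups at these primes.

\subsection{The Shimura curve}
Choose $\nu\in F_+^\times$ generating the product of $\QQ$ and a fixed ideal prime to $p$ and to all $\Sigma_\psi$. Choose $a$ with $\eta(a)=-1$, such that $\eta_v(-a\nu)=-1$ at the non-split $v\in\bigcup\Sigma_\psi$ and $a$ is a unit at the split ones. Consider the quaternion algebra $\widehat B=\widehat K\oplus\widehat K\mathbf j$ with $\Nrd\mathbf j=a/\nu$, and the quadratic form
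\[
Q(x_1+x_2\mathbf j)=\nu\Nrd(x_1+x_2\mathbf j)=\nu N(x_1)+aN(x_2).
\]
It is ramified at $\QQ$ and at the non-split $v\in\bigcup\Sigma_\psi$. Together with the real places, it has an odd number of ramified places. So it defines a tower of compact Shimura curves $C_\K$ over $F$. We use the following facts \cite[Chapters 3 and 8]{YZZ}.

\begin{itemize}
\item There are CM points $[k]$, for $k\in\widehat K^\times/K^\times$, on which $\Gal(K^{\mathrm{ab}}/K)$ acts by translation. We normalize the Artin map so that $k'$ sends $[k]$ to $[k/k']$.
\item Let $w$ be a place of $\Qb$ above a ramified place $v$, real or finite, with $\K_v$ maximal in the finite case. Let $B=K\oplus K\mathbf j_w$ be the algebra over $F$ obtained by making $v$ split. At $w$, the curve is uniformized by $B^\times$ acting on the complex or Drinfeld upper half plane, and $[k]=[z_0,k]$ with $z_0$ fixed by $K^\times$.
\item If $v$ splits in $K$ and $\K_v$ is maximal, the curve has good reduction at $v$. Two CM points with the same reduction have the same image in $K^\times\backslash\widehat B^{v\times}/\K^v$.
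\end{itemize}

For $w=w_j$ or $\lambda_k$, define $b_w$ by $\mathbf j_w=b_w\mathbf j$ away from $v$. Then $\nu\Nrd\mathbf j_w=aN(b_w)$ if $w=w_j$. If $w=\lambda_k$, choose the component at $\q_k$ so that $\nu\Nrd\mathbf j_w=aN(b_w)\varpi_{\q_k}$. This gives part (1). We now fix $\psi$.

\subsection{A formal series with coefficients in $A_\psi$}
At $v\mid\QQ$ and at non-split $v\in\Sigma_\psi$, let $\phi_v$ be the characteristic function of $\{Q(x)\in\O_{F,v}\}$. At split $v\in\Sigma_\psi$, use $\O_{K,v}+\O_{K,v}\mathbf j$. These functions are bi-invariant under maximal compact subgroups. Write the product over the non-split $v\in\Sigma_\psi$ as $\sum_{s=1}^r\phi_s'(x_1)\phi_s''(x_2)$ with $r$ minimal. The factors are invariant under the local norm one groups.

Choose two further primes $\fr,\fr'\nmid p$. Complete the $\phi_s''$ to Schwartz functions on $\widehat K$, by common factors, so that they vanish near $0$ at $\fr$ and the forms $f_s=f_{a,\phi_s''}$ are non-zero. Complete the $\phi_s'$ to functions $\phi_{is}'$ by a factor at $\fr'$ depending on an index $i$, and by the characteristic function of $\O_{K,v}$ elsewhere. None of this depends on $n$. Put
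\[
\phi_i=\sum_s\phi_{is}'\otimes\phi_s'',\qquad g_{is}=\int_{\widehat K^1/K^1}\sum_{x\in K}\phi_{is}'(hx)\,q^{\nu N(x)}\,dh,\qquad f=(f_s)_s.
\]

We can choose finitely many $i$ so that the matrix $g=(g_{is})$ has rank $r$ at every point of $\mathcal H^d$. Otherwise the adelic theta function of a non-zero combination of the $\phi_s'$ would vanish on $\SL_2(F)\,g_\tau\SL_2(F_{\fr'})$, for some $g_\tau\in\SL_2(\R)^d$ and every factor at $\fr'$. By strong approximation it would vanish identically, which its Fourier coefficients rule out. We obtain a locally split exact sequence of vector bundles on $Y_0(\QQ)^\circ$,
\begin{equation}\label{eq:res}
0\to\omega^{\oplus r}\xrightarrow{\ g\ }(\omega^2)^{\oplus r'}\xrightarrow{\ g'\ }(\omega^{k'})^{\oplus r''},
\end{equation}
which is pulled back by $\tau\mapsto\nu\tau$ from a fixed variety. On the integral model it is therefore locally split exact up to a bounded power of $p$.

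Let $\Gamma$ be the level group of $Y_0(\QQ)^\circ$. A \emph{formal form} is a collection of series $\sum_{t\geq0}a_\gamma(t)q^t$, indexed by the elements $\gamma$ in the $q$-expansion principle above; we take $\gamma\equiv1$ modulo a high power of $\QQ$. A \emph{relation} is a finite $R$-linear combination $c=\sum c_\gamma(t)a_\gamma(t)$ of coefficients which vanishes on $M_2(\Gamma)$.

For $t\gg0$, let $Z_t(\phi)$ be the Hecke correspondence $\sum_x\phi(x)\,x$, where $x$ runs over $\widehat B^\times/\K$ with $Q(x)\in t\Nrd\K$. On a uniformized component it is the sum of the graphs of the $x\in B$ with $Q(x)=t$, weighted by a translate of $\phi$. By \cite{KM}, the series $\sum Z_t(\phi)q^t$, acting on the Jacobian, is a modular form of weight two, equivariantly for the Weil representation. So for a relation $c$, the correspondence $Z_{i,c}=\sum c_\gamma(t)Z_t(\gamma\phi_i)$ kills the Jacobian.

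The divisor $P_k=\int_{\widehat K^1/K^1}\chi(h)[kh]\,dh$ has degree zero and lies on one component. Write $Z_{i,c}P_k=\operatorname{div}f_{i,c,k}$. The supports of this divisor and of $P_k$ are disjoint, by the condition at $\fr$. Define
\[
\alpha_{i,c}=\int_{\widehat K^\times/K^\times}\psi(k)\,f_{i,c,k}(P_k)\,dk.
\]
The integrals are averages over fixed finite groups, and the endomorphism ring of the Jacobian is torsion-free. So the denominators are bounded, and after scaling the $\phi_i$ by a fixed integer, $\alpha_{i,c}\in A_\psi$. The relations form a direct summand of the module of all combinations of coefficients. Hence there is a vector $\Psi=(\Psi_i)$ of formal forms over $A_\psi$ with $c(\Psi_i)=\alpha_{i,c}$ for every relation $c$.

\subsection{Local computations}

\begin{lemma}\label{lem:local}
There are identities of the following shape.
\begin{enumerate}
\item $\log|\Psi|_{w_j}=\mathcal G+g\,\Xi$, where $\Xi$ is smooth and $\mathcal G$ is a smooth form of weight two for $\Gamma$ with $\db\mathcal G=\pm\chi(b_{w_j})\,g\,\omega_f^{\{j\}}$.
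\item For $w$ above $v\in\Sigma_\psi$, at the cusp $\infty$, $\ord_w\Psi=\mathcal G+g\,\Xi$, where $\Xi$ is formal and $\mathcal G$ is a holomorphic modular form.
\item For $w=\lambda_k$ and $\q=\q_k$, $\log N\Psi\approx\mathcal G+g\,\Xi$ modulo $p^n$. Here $\Xi$ is formal, and $\mathcal G$ is an integral modular form for some $\Gamma\cap\Gamma_1(\q^e)$ such that
\[
\mathcal G|\delta-\mathcal G\approx\pm\Sh(\delta)\,\chi(b_{\lambda_k})\,g\cdot(f|\q)\pmod{p^n},\qquad\delta\in\Gamma\cap\Gamma_0(\q^e).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to check each identity after applying all relations, since a modular form for $\Gamma$ can be absorbed in $\mathcal G$. We omit $i$ and $\gamma$. In (2) we may take $\K_v$ maximal. If $v$ is split, the two divisors have disjoint reductions by the condition at $\fr$, so $\ord_w\alpha_c=0$.

In the other cases, use the uniformization at $w$. By strong approximation, $P_k=\sum_\alpha n_\alpha[z_\alpha,k]$, where $z_\alpha\in K_v\setminus F_v$ and $\sum n_\alpha=0$. A pair $z,z'\in K_v\setminus F_v$ gives an orthogonal decomposition $x=x_1+x_2$ of $B_v$, where $x_1$ sends $z'$ to $z$ and $x_2$ sends $z'$ to $\overline z$. Put $\rho(x;z,z')=-Q(x_2)$. Then
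\begin{equation}\label{eq:rho}
\frac{\rho(x;z,z')}{Q(x)}=-\frac{N(z-xz')}{(z-\overline z)(xz'-x\overline{z'})}.
\end{equation}
For the points $[kh],[kh']$, this is the decomposition $B=K\oplus K\mathbf j_w$, and the Schwartz function is evaluated at
\[
(kh)^{-1}(x_1+x_2\mathbf j_w)kh'=x_1h'/h+(hh'k/\overline k)^{-1}b_wx_2\,\mathbf j.
\]
The weight is $\psi(k)\chi(hh')=\chi(hh'k/\overline k)$. So our averages turn sums over $x_1$ into entries of $g$, and sums over $x_2$ into integrals as in \eqref{eq:theta}.

(1) Let $E_1(r)=\int_r^\infty e^{-s}ds/s$ and consider Kudla's series
\[
\mathcal E(\tau,z)=\sum_\beta n_\beta\sum_{x\in B}\phi(k^{-1}xk)\,E_1\big(4\pi y_j\,\rho(x;z,z_\beta)\big)\,q^{Q(x)}.
\]
By \cite{Ku}, $dd^c_z\mathcal E+\sum_t\delta_{Z_tP_k}q^t$ is a Kudla--Millson theta form, which is smooth and has weight two in $\tau$. Its integral over the curve is zero. Let $\mathcal G(\tau,z)$ be its potential of mean zero, which again has weight two. The $t$th coefficient of $\mathcal E-\mathcal G$ is a Green function for $Z_tP_k$ if $t\gg0$, and is constant in $z$ otherwise. Evaluate at $P_k$ and average over $k$. We get a holomorphic series on which $c$ takes the value $-\log|\alpha_c|_{w_j}$. The term $\mathcal E$ becomes $g$ times a sum over $x_2$. Since $\db E_1(4\pi y_j\rho)=-e^{-4\pi y_j\rho}\,\db\log y_j$, the formula for $\db\mathcal G$ follows from \eqref{eq:theta}.

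(2) and (3). Let $L$ be $\ord$ or $\log$. On a Mumford curve, the product over $x$ of the functions $\prod_\beta(z-xz_\beta)^{n_\beta}$, with the weights defining $Z_c$, is a theta function with divisor $Z_cP_k$ \cite{GP}. Its factor of automorphy is the image under $Z_c$ of a point of the torus uniformizing the Jacobian. It is therefore trivial, and the product is $f_{c,k}$. By \eqref{eq:rho}, $L(Nf_{c,k}(P_k))$ is the value of $c$ on
\[
\sum_{x\in B}\phi^v(k^{-1}xk)\,\Phi_0(x)\,q^{Q(x)},\qquad\Phi_0(x)=\mathbf 1(Q(x))\sum_{\alpha,\beta}n_\alpha n_\beta\,L(\rho(x;z_\alpha,z_\beta)),
\]
where $\mathbf 1$ is the characteristic function of $\O_{F,v}$. The function $\Phi_0$ on $B_v$ has compact support, because the cross-ratios involved tend to $1$ as $x\to\infty$ with $Q(x)$ bounded. Its singular part is
\[
\Phi_1(x)=\sum_{\alpha,\beta}n_\alpha n_\beta\,\mathbf 1(Q(x_1))\,\mathbf 1(Q(x_2))\,L(-Q(x_2)),
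\]
where each term uses the decomposition for $(z_\alpha,z_\beta)$. This contributes a series $g\,\Xi$. Each term of $\Phi=\Phi_0-\Phi_1$ vanishes where $Q(x_2)$ is integral, so $\Phi$ is a Schwartz function. As $B$ is totally definite, $\Phi$ contributes a holomorphic theta series $\mathcal G$. This proves (2).

In (3), lift the values of $\Phi$ to characteristic zero, preserving its support. Since $Q$ is integral on the support, $\mathcal G$ has level $\Gamma_1(\q^e)$ at $\q$. For $u\in\O_{F,v}^\times$, using $\sum n_\alpha=0$,
\[
\Phi(ux)-\Phi(x)\equiv-2\log(u)\sum_{\alpha,\beta}n_\alpha n_\beta\,\mathbf 1(Q(x_1))\,\mathbf 1(Q(x_2))\pmod{p^n}.
\]
The element $\operatorname{diag}(u,u^{-1})$ acts by $x\mapsto ux$, and $\Sh$ takes the value $2\log u$ on it. Now apply \eqref{eq:theta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unit}]
By Lemma~\ref{lem:local}~(1), $\log|g'\Psi|_{w_j}=g'\mathcal G$ is a holomorphic modular form with values in the image of $g'$. The logarithms are jointly injective, so the same is true of $g'\Psi$, with coefficients in $A_\psi$. The connecting map of \eqref{eq:res} sends it to a class
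\[
\xi\in H^1(Y_0(\QQ)^\circ,\omega)^{\oplus r}\otimes A_\psi,\qquad\log|\xi|_{w_j}=\pm\chi(b_{w_j})\,\e_j\otimes f.
\]
Here we use that $H^1(X^\circ,\omega)$ injects into $H^1(Y^\circ,\omega)$, and the latter into analytic cohomology, because the cusps have codimension at least two. By injectivity of the logarithms again, the first component of $\xi$ is $\bu\otimes f_1$ for a candidate $\bu$, which we may assume independent of $n$. By Lemma~\ref{lem:local}~(2), its valuations above $\Sigma_\psi$ vanish. Hence $\bu\in\Lambda^1\otimes U_\psi$.

The form $g'\Psi$ has integral expansions, so $\xi$ is defined on the integral model with bounded denominators. Lemma~\ref{lem:local}~(3) and the $q$-expansion principle trivialize the torsor $\log N\xi$ on the covering of level $\Gamma_1(\q^e)$, and give its descent cocycle. Thus, at level $\Gamma\cap\Gamma_0(\q^e)$,
\[
\log N\xi\approx\pm\chi(b_{\lambda_k})\,\Sh\cup(f|\q).
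\]
Push forward to $\Y^\circ$. Modulo $p^n$, the degree is $2^d$ over $\Y^\circ$ and $2^{d-1}$ over $\Y_0(\q)^\circ$. In the limit we get the second formula, provided that the torsion of $H^1(\Y,\omega)$ and the kernel of $H^1(\X,\omega/p^n)\to H^1(\Y,\omega/p^n)$ are bounded. Both are controlled by the torsion of $H^1(\X,\omega)$ and by $H^2_x(\X,\omega)$ at the closed points $x$ of the cusps. The latter has finite length because $\X$ is normal of dimension at least three.
\end{proof}

\section{A theta kernel in coherent cohomology}\label{sec:kernel}

Let $\iota_j$ be the contraction operator on $\Lambda_\C$ dual to $\e_j$. The aim of this section is to construct these operators from algebraic cycles.

\subsection{The kernel}
Let $(V,Q)$ be a quadratic space over $F$ of signature $(2m-2,2)$ at every real place. On its Shimura variety, let $\omega=\bigotimes\omega_j$ be the product of the tautological line bundles. A vector $x\in V$ defines holomorphic sections $s_j$ of $\omega_j^{-1}$ on the symmetric domain. Let $-\rho_j\leq0$ be the norm of the projection of $x$ to the $j$th negative plane. Define a smooth section $u_j$ of $\omega_j$ by $s_ju_j=4\pi y_j\rho_j$. With $\db$ taken both in $\tau$ and on the domain, put
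\begin{gather*}
\theta(x)=q^{Q(x)}\bigwedge_je^{-s_ju_j}\,\db u_j,\\
\Xi(x)=-q^{Q(x)}\int_1^\infty e^{-r\sum s_ju_j}r^{d-1}dr\cdot\sum_j(-1)^{j-1}u_j\bigwedge_{k\neq j}\db u_k.
\end{gather*}
The form $\theta(x)$ is closed, since its $j$th factor is $\db((1-e^{-s_ju_j})/s_j)$. The $d\overline\tau_j$-component of this factor is the Siegel Gaussian times a linear form on the negative plane. Its other components are $y_j$ times the Gaussian times a linear form on the positive part. Both have weight $m-1$. So for a Schwartz function $\phi$ on $V\otimes\widehat F$,
\[
\Theta(\phi)=\sum_{x\in V}\phi(x)\theta(x)=\sum_t\Theta_t(\phi)\,q^t
\]
is a closed $(0,d)$-form of moderate growth, with values in $\omega^{m-1}\boxtimes\omega$.

Off $\{s_1=\dots=s_d=0\}$ we have $\db\Xi(x)=\theta(x)$, and along this locus $\Xi(x)$ has the Bochner--Martinelli singularity. Hence for fixed $\tau$ and $t\gg0$, the form $\Theta_t(\phi)$ represents the image of the algebraic local cohomology class
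\[
Z_t(\phi)=\pm\sum_{Q(x)=t}\phi(x)\Big[\frac1{s_1\cdots s_d}\Big],
\]
which is supported on a special cycle of codimension $d$. For other $t$ it is exact, and we put $Z_t(\phi)=0$.

Fix an even $m>2d+2$. Let $V_0=(M_2(F),\det)$, let $L$ be a sum of $2m-4$ squares, and let $V=V_0\oplus L$. Write $M^\sharp$ for the Shimura variety of $\SO(V)$ at a neat level.

\begin{lemma}\label{lem:vanish}
For $k\leq d$, the algebraic and analytic groups $H^k(M^\sharp,\omega)$ agree and have finite dimension. They vanish for $k<d$. Every class of degree $d$ is represented by an automorphic form of type $(1,\dots,1)$, that is, of degree one at each real place.
\end{lemma}
\begin{proof}
In degrees less than the codimension of the minimal boundary minus one, both groups equal the cohomology of the canonical extension \cite[\S4.2]{La}. That codimension is $(2m-3)d$. By \cite{Su}, they are therefore the relative Lie algebra cohomology of the space of automorphic forms, for the parabolic subalgebra $\mathfrak h$ which stabilizes the tautological lines.

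By Franke's filtration \cite[Theorem 14]{Fr}, the quotient of this space by the square-integrable forms is built from summands of representations induced from proper parabolics, with exponents in the closed positive chamber. We claim that these have no cohomology in degree $k\leq d$, already at one real place.

By induction in stages, we may induce from the stabilizer $P$ of an isotropic line or plane $E$. The generator of the split center of its Levi acts on the inducing module with eigenvalues of real part at least $m-1$. By Shapiro's lemma, the cohomology is that of $\mathfrak h\cap\operatorname{Lie}P_\C$, relative to the maximal compact subgroup of $P$. The tautological line $z$ lies in a unique isotropic subspace $E'\subseteq E_\C+z+\overline z$ dual to $E$. Consider the element acting by $1$ on $E$, by $-1$ on $E'$, and by $0$ on their orthogonal complement. It lies in $\mathfrak h\cap\operatorname{Lie}P_\C$ and commutes with the compact group, so it acts by zero on cohomology. But it is conjugate to the above generator under the unipotent radical. So its eigenvalues on $k$-cochains have real part at least $m-2-2k>0$. This proves the claim.

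In a unitary representation every class is harmonic, and the cohomology is a tensor product over the real places. A factor has no cohomology in degree zero: a non-trivial unitary holomorphic representation of $\SO(2m-2,2)$ of scalar weight has weight at least $m-2>1$ \cite{Wa}. The lemma follows.
\end{proof}

\subsection{Operators of degree $-1$}
Let $M\subseteq Y\times Y$ be the locus of pairs lying in the same component. It is the Shimura variety of $\operatorname{GSpin}(V_0)$, and at suitable levels there is a map $\jmath\colon M\to M^\sharp$ with $\jmath^*\omega=\omega\boxtimes\omega$. Let $\phi_0$ be a Schwartz function on $V_0\otimes\widehat F$ vanishing near $0$ at a prime $\fr\nmid p$. As in Section~\ref{sec:one}, choose finitely many Schwartz functions $\phi_i$ on $L\otimes\widehat F$ whose theta series $g_i$ have no common zero on $\mathcal H^d$. Then $\jmath^*\Theta(\phi_0\otimes\phi_i)=g_i\Theta(\phi_0)$.

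Call $c=(c_i)$ \emph{admissible} if each $c_i$ is a finite combination of Fourier coefficients at $\infty$ which kills modular forms of weight $m-1$, and $\sum c_i(g_iE)=0$ for every formal series $E=\sum_{t\geq0}E_tq^t$. Let $\kappa$ be a $(0,1)$-form of weight one on $Y^\circ$. Suppose that $\kappa=\db E$ near $\infty$ and $g_i\kappa=\db\mathcal G_i$ on $Y^\circ$. Then
\[
\langle c,\kappa\rangle=\sum_ic_i(\mathcal G_i-g_iE)
\]
depends only on the class of $\kappa$, by Koecher's principle.

If $\langle c,\kappa\rangle=0$ for all admissible $c$, then $\kappa$ is exact. Indeed, by linear duality we may change the $\mathcal G_i$ by modular forms so that $\mathcal G_i-g_iE=g_iE'$ for one formal series $E'$. Then $g_i\mathcal G_{i'}-g_{i'}\mathcal G_i$ is holomorphic with zero expansion, so the $\mathcal G_i/g_i$ glue to a primitive.

For admissible $c$, put $Z_c=\sum_{i,t}c_i(t)Z_t(\phi_0\otimes\phi_i)$. Pairing $\Theta$ with a closed compactly supported form on $M^\sharp$ gives a holomorphic modular form. Hence $Z_c$ maps to zero in $H^d(M^\sharp,\omega)$. By Lemma~\ref{lem:vanish}, it is the residue of a unique algebraic class
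\[
\Phi\in H^{d-1}(M^\sharp\setminus|Z_c|,\omega).
\]
The cycle meets $M$ properly, by the condition at $\fr$, and $\jmath^*Z_c=0$ by admissibility. So $\jmath^*\Phi$ extends uniquely to $M$. Extending by zero, we get
\[
h\in H^{d-1}(Y\times Y,\omega\boxtimes\omega).
\]

\begin{proposition}\label{prop:lower}
The class $h$ extends to the toroidal compactification. The operator it induces on $\Lambda_\C\otimes\Pi_f^\K$ has the form $\sum_j\iota_j\otimes E_j$. As $\phi_0$, $c$, and the levels vary, its matrix coefficients with respect to $\Pi_f$ span $\bigoplus_j\C\iota_j$.
\end{proposition}
\begin{proof}
Let $\gamma$ be a closed compactly supported form on $M$, viewed as a functional on $(0,d-1)$-forms, and put $\kappa=\gamma(\Theta(\phi_0))$. By Lemma~\ref{lem:vanish} and Serre duality, there is a compactly supported current $\gamma'$ on $M^\sharp$ with $\gamma'\circ\db=\gamma\circ\jmath^*$. Then $\mathcal G_i=\gamma'(\Theta(\phi_0\otimes\phi_i))$ satisfies $\db\mathcal G_i=g_i\kappa$.

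The class $\Phi$ is the difference of two primitives of $\sum c_i(t)\Theta_t(\phi_0\otimes\phi_i)$: a smooth one, and the one given by $\Xi$. On $M$, the terms of the latter coming from $x\in V_0$ with $\det x\geq0$ cancel. Hence
\[
\gamma(h)=\sum_ic_i(\mathcal G_i-g_iE^-),\qquad E^-=\sum_{\det x\not\geq0}\phi_0(x)\,\gamma(\Xi(x)),
\]
with coefficients taken at any fixed large $y$. Suppose $\kappa$ has a primitive $E$ near $\infty$. The Fourier modes $t\not\geq0$ of $E-E^-$ are holomorphic, bounded, and invariant under units, so they vanish by Koecher's argument. Thus $\gamma(h)=\langle c,\kappa\rangle$.

If $\gamma$ has a rapidly decreasing primitive, then $\kappa$ is exact and $\gamma(h)=0$. Rapidly decreasing forms compute the cohomology of the subcanonical extension \cite{Har}, and compactly supported classes separate algebraic classes on $Y\times Y$. By Serre duality, $h$ extends.

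A cuspidal class of positive degree is trivial near the cusps of $X$, so it has a compactly supported representative. Take $\gamma$ representing $\omega_f^J\boxtimes\omega_{f'}^{J'}$, where $f\in\Pi_f$, $f'\in\Pi_f^\vee$, and $|J|+|J'|=d+1$. By Stokes' theorem, $\kappa$ is cohomologous to the integral of $\Theta(\phi_0)$ against $\omega_f^J\boxtimes\omega_{f'}^{J'}$. The constant terms of this integral vanish by cuspidality. For $t\neq0$, its $t$th coefficient unfolds to the product of
\begin{equation}\label{eq:unfold}
\int_{x\in M_2(\widehat F),\ \det x=t}\phi_0(x)\,\langle xf,f'\rangle\,dx
\end{equation}
and a matrix coefficient of a graded tensor product of archimedean operators. The $j$th operator acts on the span of the holomorphic and the antiholomorphic vector, as follows.
\begin{itemize}
\item If $t_j>0$, the part of $\theta$ without $d\overline\tau_j$ is dual to the graph of $x$, and acts as a non-zero scalar. The $d\overline\tau_j$-part acts as zero, because $x$ does not interchange the two limits of discrete series.
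\item If $t_j<0$, then $s_j$ has no zero, so the part without $d\overline\tau_j$ is exact and acts as zero. The $d\overline\tau_j$-part acts as a multiple of $\iota_j$. In polar coordinates $\rho_j=|t_j|\cosh^2(r/2)$, and the matrix coefficient is $\cosh(r/2)^{-1}$. So the multiple is a non-zero constant times
\[
\int_0^\infty e^{-4\pi y_j|t_j|\cosh^2(r/2)}\sinh r\,dr=\frac{e^{-4\pi y_j|t_j|}}{2\pi y_j|t_j|}.
\]
\end{itemize}
Therefore $[\kappa]=\pm\sum_j\langle\iota_j\e_J,\e_{J'}\rangle[\kappa_j]$, where $\kappa_j$ is a harmonic cusp form of type $\{j\}$ independent of $J$ and $J'$. The matrix coefficient of $h$ at $(f,f')$ is thus $\sum_j\langle c,\kappa_j\rangle\iota_j$.

Given $j$, choose $x_0\in\GL_2(F)$ with determinant negative exactly at $j$, and $f,f'$ with $\langle x_0f,f'\rangle\neq0$. Take $\phi_0$ concentrated near $x_0$ at the bad primes. Then \eqref{eq:unfold} is non-zero for $t=\det x_0$, so $\kappa_j\neq0$. The non-zero $\kappa_j$ have independent classes, and admissible $c$ separate such classes. This proves the last assertion.
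\end{proof}

\section{Derived Hecke operators in higher degree}\label{sec:higher}

This section is devoted to the following result.

\begin{theorem}\label{thm:wedge}
For every Taylor--Wiles place $\lambda$ and $\xi\in\Lambda_\C^k$, we have $D_\lambda\xi=\pm D_\lambda(1)\wedge\xi$. The sign depends only on $d$ and $k$.
\end{theorem}

We fix $\Phi$ and $h$ as in Section~\ref{sec:kernel}. They do not depend on $n$.

\subsection{Integral models}
At hyperspecial level at $p$, the variety of $\SO(V)$ and the bundle $\omega$ have functorial smooth integral models, equivariant for the Hecke action away from $p$ \cite{Ki,Lo}. Let $\M^\sharp$ be the normalization in $M^\sharp$. Then $\jmath$ extends to the closure $\M$ of $M$ in $\Y\times\Y$.

Let $\mathsf G=\SO(V)(F_\q)$, a split group. Let $\mathsf K$ be the stabilizer of the self-dual lattice $\mathcal N=M_2(\O_{F,\q})\oplus\O_{F,\q}^{2m-4}$. Let $\mathsf K'$ be the stabilizer of a lattice which is self-dual for $\varpi_\q^{-1}Q$. For a compact open $\mathsf J\subset\mathsf G$, write $\M^\sharp_{\mathsf J}$ for the model of level $\mathsf J$ at $\q$, and $\M^\sharp_\infty$ for the tower. Let $\cZ$ be the union of the $\mathsf G$-translates of the closures of the cycles $Z_t(\phi_0\otimes\phi_i)$ occurring in $Z_c$. Supports in $\cZ$ mean supports in a finite union of these.

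\begin{lemma}\label{lem:models}
\leavevmode
\begin{enumerate}
\item For $\mathsf J=\mathsf K,\mathsf K'$ and $k\leq d+1$, the torsion of $H^k(\M^\sharp_{\mathsf J},\omega)$ is bounded.
\item The groups $H^k_\cZ(\M^\sharp_\infty,\omega)$ for $k<d$, and the torsion of $H^d_\cZ(\M^\sharp_\infty,\omega)$, are killed by a bounded power of $p$. The same holds for $\jmath^{-1}\cZ$ in the tower over $\M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Push $\omega$ forward to the smooth model. We get a fixed coherent sheaf, locally free on the generic fiber. Dualizing a locally free resolution of its dual gives a right resolution by vector bundles, exact up to bounded torsion. So we may replace $\omega$ by a vector bundle on the smooth model.

(1) Each component has a finite \'etale covering of Hodge type. That covering has a projective minimal compactification whose boundary has relative dimension $d$ \cite{MP}. The boundary has codimension at least $k+2$, so $H^k$ is finitely generated \cite[VIII.2.3]{SGA2}. For $\mathsf K'$, conjugate by a rational similitude of $V$ which is a unit at $p$ and whose multiplier generates $\q$ times a fixed ideal. This identifies $\M^\sharp_{\mathsf K'}$ with one of finitely many fixed models.

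(2) By depth, it suffices to show that the supports have codimension at least $d$ in both fibers. Only the special fiber of $\jmath^{-1}\cZ$ needs an argument. On the normalization of $\cZ$, the vector $x$ extends to a section of the $\fr$-adic local system of $V$. On $\M$ its $V_0$-component is non-zero, by the condition on $\phi_0$. So at a generic point of the special fiber of $\jmath^{-1}\cZ$ there is a non-zero map between the Tate modules of the two abelian varieties, over a finite extension. By Zarhin's theorem \cite{Za}, they are $F$-linearly isogenous. The dimension is thus at most the sum of the dimensions of a Newton stratum and of the corresponding Rapoport--Zink space. By \cite[Theorems 1.1 and 1.2]{Ham}, this sum is $d$ minus the defect, hence at most $d$.
\end{proof}

Let $\cS$ be the module of $\O$-valued Schwartz functions on $V_\q$. Replacing the component $1_{\mathcal N}$ at $\q$ in the definition of $Z_c$ gives a $\mathsf G$-equivariant map $\cS\to H^d_\cZ(\M^\sharp_\infty,\omega)$. Its denominators are bounded: \'etale locally, these classes are $\O$-linear combinations of the classes of the branches of finitely many fixed cycles. By Lemma~\ref{lem:models}~(2), we get a triangle of complexes of smooth $\mathsf G$-modules
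\[
\mathcal C\to\cS\to R\Gamma(\M^\sharp_\infty,\omega)[d].
\]
Strictly speaking, one first replaces $\cS$ by its fiber product with $(\tau_{\leq d}R\Gamma_\cZ)[d]$ over $H^d_\cZ$, which changes it only by bounded torsion. Put $\bH^k(\mathsf J)=H^k(\mathsf J,\mathcal C\otimes^{\mathbf L}\Z/p^n)$. Up to bounded torsion, there is an exact sequence
\begin{equation}\label{eq:cone}
(\cS/p^n)^{\mathsf J}\to H^d(\M^\sharp_{\mathsf J},\omega/p^n)\to\bH^1(\mathsf J)\to H^1(\mathsf J,\cS/p^n).
\end{equation}
The class $\Phi$ defines an element of $H^0(\mathsf K,\mathcal C)$ above $1_{\mathcal N}$.

We make the same construction on $\M$. The restriction of a cycle from $\cS$ is a sum, over vectors of $L$, of cycles $Z_{t_0}(\phi_0^\q\otimes\phi')$. Each summand can be isolated by the choice of function at $\q$, so it has bounded denominators. In place of $\cS$ we use the span of these summands. It is a direct sum of modules of Schwartz functions on quadrics in $V_{0,\q}$, so its invariants modulo $p^n$ lift. By Lemma~\ref{lem:models}~(2), restriction maps the first construction to the second, and it sends $\Phi$ to the image of $h$.

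\subsection{A computation at Iwahori level}
Call a class in $\bH^1(\mathsf J)$ \emph{liftable} if a bounded multiple of it comes from $H^d(\M^\sharp_{\mathsf J},\omega)$. This property is preserved by Hecke operators.

Every class of level $\mathsf K$ or $\mathsf K'$ is liftable. Indeed, $\cS$ is a union of permutation modules on cosets of lattices. The stabilizers are extensions of special orthogonal groups over $\O_F/\q$, in at least $2m-2$ variables, by groups of order prime to $p$. They have no characters of order $p$, so the last term of \eqref{eq:cone} vanishes. Now use Lemma~\ref{lem:models}~(1).

Let $\xi_0=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)\in V_0$, and let $\mathsf I_0\subset\mathsf K$ be the image of the pairs of elements of $\K_0(\q)$ with equal determinant. Choose an Iwahori subgroup $\mathsf I$ between $\mathsf I_0$ and $\mathsf K$ which fixes the line through $\xi_0$ modulo $\q$.

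Since $\Nm\q\equiv1$, the Iwahori--Hecke algebra modulo $p^n$ is the group algebra of $\Z^m\rtimes W$, where $W$ is the Weyl group of type $D_m$; compare \cite[\S4]{Ve}. Write $\sx_1,\dots,\sx_m$ for the translations and $\Sh_1,\dots,\Sh_m\in H^1(\mathsf I,\Z/p^n)$ for the logarithms of the diagonal entries, with the index $1$ corresponding to $\xi_0$. We use three standard properties of the action on $\bH^*(\mathsf I)$:
\begin{itemize}
\item translations commute with $\Sh_i\cup$, and $W$ acts on the $\Sh_i$ by signed permutations;
\item corestriction to a hyperspecial subgroup containing $\mathsf I$, followed by restriction, is the sum over its Weyl group;
\item on classes of level $\mathsf K$, a spherical Hecke operator acts as its Satake transform.
\end{itemize}
By the second property, a class in $\bH^1(\mathsf I)$ is liftable if it is fixed by the stabilizer in $\Z^m\rtimes W$ of $0$ or of $(\frac12,\dots,\frac12)$.

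\begin{lemma}\label{lem:iwahori}
The class $\Sh_1\cup(\sx_1-1)^{4m-3}\Phi$ is liftable.
\end{lemma}
\begin{proof}
Put $\sy_i=\sx_i-2+\sx_i^{-1}$. By the unramified theta correspondence \cite{Ra}, an $\mathrm O(V)$-invariant spherical operator kills $1_{\mathcal N}$ if its Satake transform vanishes at all points $(x,1,\Nm\q,\dots,\Nm\q^{m-2})$. This applies to the coefficient of $z^k$, for $k\geq2$, in
\[
\prod_{i=1}^m(1+\sy_iz)\prod_{l=0}^{m-2}\big(1+(\Nm\q^l-2+\Nm\q^{-l})z\big)^{-1}.
\]
Such an operator sends $\Phi$ into the image of $H^{d-1}(\M^\sharp_{\mathsf K},\omega)$, which is bounded torsion by Lemmas~\ref{lem:vanish} and~\ref{lem:models}. Hence the elementary symmetric functions satisfy $e_k(\sy)\Phi\approx0$ for $k\geq2$.

Write $e_k(\sy)=\sy_1e_{k-1}'+e_k'$, where $e_k'$ involves only $\sy_2,\dots,\sy_m$. Then $e_k'\Phi\approx(-\sy_1)^{k-1}e_1'\Phi$, and $e_m'=0$. So every $e_k'$ with $k\geq1$ kills $\Phi'=\sy_1^{m-1}\Phi$. Therefore
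\begin{equation}\label{eq:nilp}
\sy_i^{m-1}\Phi'\approx0\qquad(i\geq2).
\end{equation}

Let $P(y)$ be the polynomial $(1-(-y/4)^{m-1})/(y+4)$, and put
\[
\Omega_0=\sum_i\Sh_i\,(\sx_i-\sx_i^{-1})P(\sy_i),\qquad\Omega_1=\sum_i\Sh_i\,(\sx_i-1)\prod_{k\neq i}(\sx_k+1).
\]
Both $\Omega_0$ and $(\sx_1\cdots\sx_m)^{-1/2}\Omega_1$ are $W$-invariant. So $\Omega_0\Phi$ and $\Omega_1\Phi$ are liftable. Since $(\sx_i+1)(\sx_i-\sx_i^{-1})=(\sx_i-1)(\sy_i+4)$, we have
\[
\Omega_1-\Omega_0\prod_k(\sx_k+1)=\sum_i\Sh_i\,(\sx_i-1)(-\sy_i/4)^{m-1}\prod_{k\neq i}(\sx_k+1).
\]
Apply this to $\Phi'$. By \eqref{eq:nilp}, only $i=1$ survives. For $k\geq2$, the element $\sx_k+1$ is invertible modulo $\sy_k^{m-1}$, as $p$ is odd. So $\Sh_1(\sx_1-1)\sy_1^{2m-2}\Phi$ is liftable. Finally, $\sy_1=(\sx_1-1)^2/\sx_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:wedge}}
We restrict Lemma~\ref{lem:iwahori} to $\M$ at level $\mathsf I_0$, that is, to $\Y_0(\q)\times\Y_0(\q)$. There $2\Sh_1$ becomes the sum $\Sh'+\Sh''$ of the Shimura classes of the two factors.

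Modulo $p^n$, and for $r\geq1$, the class $\sx_1^r\Phi$ is the sum of the translates of $\Phi$ to the lattices
\[
\varpi_\q^{-r}\O_{F,\q}\,\xi+\{x\in\mathcal N:(x,\xi)\in\q^r\}.
\]
Here $\xi$ runs over isotropic lifts of the isotropic lines in $\mathcal N/\q^r$ which reduce to that of $\xi_0$. Suppose the $L$-component of $\xi$ is non-zero modulo $\q^r$. An element of $\mathsf I_0$ fixing this line acts on it by a scalar congruent to $1$ modulo $\q$, because it acts trivially on $L$. So $\Sh_1$ vanishes on the stabilizer, and by the projection formula the orbit contributes nothing to $\Sh_1\cup\sx_1^r\Phi$.

The remaining terms give $\Sh_1\cup(\mathsf t\boxtimes\mathsf t)^rh$, where $\mathsf t$ is the Iwahori translation for $\GL_2$ with $\mathsf t\pi_1^*=\pi_2^*$. By \eqref{eq:cone} on $\M$, the class
\begin{equation}\label{eq:restricted}
(\Sh'+\Sh'')\cup(\mathsf t\boxtimes\mathsf t-1)^{4m-3}h
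\end{equation}
is thus, up to bounded torsion, the reduction of a sum of a class restricted from $\M^\sharp_{\mathsf I}$ and of classes of special cycles. Over $\C$, all of these are represented by forms of moderate growth and type $(1,\dots,1)$, by Lemma~\ref{lem:vanish} and the definition of $\Theta$.

Apply fixed Hecke operators which project onto $\Pi$ and $\Pi^\vee$ in the two variables. By Proposition~\ref{prop:lower}, $h$ becomes a fixed cuspidal class on $\X\times\X$. It is killed by $T_\q$ in each variable up to bounded torsion, because $\q$ is inert. So $-\mathsf t^2$ acts as the central character, and $(\mathsf t\boxtimes\mathsf t)^2h\approx h$. Hence \eqref{eq:restricted} becomes a power of $2$ times
\[
(\Sh'+\Sh'')\cup\big((\pi_2\times\pi_2)^*h-(\pi_1\times\pi_1)^*h\big).
\]
Push forward by $\pi_1\times\pi_2$. We have $\pi_{i*}\Sh=0$, since $\operatorname{PGL}_2(\O_{F,\q})$ has no character of order $p$. So the result is $\Nm\q+1\equiv2$ times the kernel of $D\circ h\pm h\circ D$, where $D$ is the derived Hecke operator modulo $p^n$.

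Now pair with fixed cuspidal classes of degrees $k$ and $d-k$, where $1\leq k\leq d-1$. These are trivial in a neighborhood of the cusps of $\X$, so they lift to functionals on the cohomology of $\Y$. A form of type $(1,\dots,1)$ pairs to zero with $\omega_f^J\boxtimes\omega_{f'}^{J'}$ unless $J'$ is the complement of $J$. Passing to the limit and using Proposition~\ref{prop:lower}, we find that for all $j$
\begin{equation}\label{eq:diag}
\iota_jD_\lambda\pm D_\lambda\iota_j\ \text{ is diagonal in the basis $\e_J$ of $\Lambda_\C^k$}\qquad(1\leq k\leq d-1).
\end{equation}
The sign depends only on $d$ and $k$.

We conclude by induction on $k$, the case $k=0$ being trivial. By \eqref{eq:diag} and the case $k-1$, the operator $E=D_\lambda\mp D_\lambda(1)\wedge$ on $\Lambda_\C^k$, with the appropriate sign, has $\iota_jE$ diagonal for all $j$. If $\e_{J'}$ occurs in $E\e_J$, then $J'\setminus\{j\}=J$ for every $j\in J'$. This is impossible, since $|J'|=k+1\geq2$. So $E=0$.\qed

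\section{The action in top degree}\label{sec:top}

It remains to prove Theorem~\ref{thm:tame}. Let $H=H_{\mathfrak c}$. By $k\mapsto k/\overline k$, identify $G$ with $\widehat K^1/K^1\mathcal U$, where $\mathcal U$ is the image of $\widehat\O_{\mathfrak c}^\times$. A character $\psi$ of $G$ is then the restriction of $\chi$.

\subsection{A ratio of regulators}
Take the elements of Theorem~\ref{thm:unit} and put $b=\prod_kb_{\lambda_k}/\prod_jb_{w_j}$. Then $b$ is independent of $\psi$, and $a'=-N(b)\varpi_\QQ$ lies in $F_+^\times$. Write $\bu=\sum\xi_i\otimes u_i$. Taking the wedge products of the two families of identities in Theorem~\ref{thm:unit} gives two multiples of $\xi_1\wedge\dots\wedge\xi_d$. In particular, the $\xi_i$ form a basis. By Theorem~\ref{thm:wedge},
\begin{equation}\label{eq:top}
\chi(b)\,D_{\lambda_1}\cdots D_{\lambda_d}(1)=\pm2^d\,\frac{\det(\log_{\lambda_k}u_i)}{\det(\log|u_i|_{w_j})}\ \e_1\wedge\dots\wedge\e_d.
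\end{equation}

\subsection{An integral cup product}
Identify $K\oplus K$ with $\End_F(K)$, where $(x,x')$ acts by $k\mapsto x\overline k+x'k$. The determinant is $N(x')-N(x)$. At $v\mid\mathfrak c$, the units of $\O_{\mathfrak c,v}$ form the complement of its maximal ideal. So the characteristic function of $\prod_{v\mid\mathfrak c}\O_{\mathfrak c,v}^\times\times\prod_{v\nmid\mathfrak c}\O_{K,v}$ can be written as $\sum_\fa n_\fa1_{\fa^\vee}$. Here $n_\fa=\pm1$, the $\fa$ are $\O_{\mathfrak c}$-stable lattices, and $\fa^\vee$ is the dual for the trace to $\Q$. Put
\[
\phi=\sum_\fa n_\fa1_{\End(\fa)}.
\]
This function is $\mathcal U$-invariant in each variable. For $h,h'\in G$, define
\[
\vartheta(h,h')=\sum_{x,x'\in K}\phi(h^{-1}bx,\,h'^{-1}x')\,q^{a'N(x)+N(x')}.
\]
The lattices $\End(\fa)$ are self-dual. So $\vartheta(h,h')$ has weight two and level $\Gamma_0(\QQ)$ in $\SL(\O_F\oplus\mathfrak d)$, where $\mathfrak d$ is the different, \emph{whatever the conductor $\mathfrak c$}. Its coefficients are integers, and its constant terms do not depend on $(h,h')$.

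Add a neat auxiliary level $\Gamma_1(\fr)$ with $\Nm\fr^2\not\equiv0,1\pmod p$. The resulting connected Hilbert modular variety has a smooth toroidal model over $\Z_p$, on which cusp forms of weight two with integral expansion are sections of the canonical bundle \cite{Di}. We may therefore define
\begin{gather*}
\beta_h=\lim_n\Tr\Big(\Sh_{\q_1}\cup\dots\cup\Sh_{\q_d}\cup\big(\vartheta(h\sigma,\sigma^{-1})-\vartheta(h,1)\big)\Big)\in\Z_p,\\
\beta=\sum_{h\in G}\beta_h\,h\in\Z_p[G].
\end{gather*}

Fix $\psi$ with $\psi^2\neq1$, and write $\phi=\sum_s\phi_s\otimes\phi_s'$ and $f_s=f_{-1,\phi_s}$. For a character $\psi'$ of $G$, let $\theta_{s,\psi'}$ be the $\psi'$-average of the theta series of $\phi_s'$. Define a functional on $\Lambda^d_\C$ by
\[
\ell_{\psi'}(\xi)=|G|\sum_s\Tr\big((\xi\otimes f_s)\cup\theta_{s,\psi'}\big).
\]
The trace is taken on $X^\circ$ and normalized to the level $\Gamma_1(\fr)$. By \eqref{eq:theta}, the average of $\psi(h)\psi'(h')\vartheta(h,h')$ is $\chi(b)\sum_s(f_s|\QQ)\theta_{s,\psi'}$. Fourier inversion and the projection formula give
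\begin{equation}\label{eq:fourier}
\psi(\beta)=\pm\sum_{\psi'}\big(\psi^{-1}\psi'(\sigma)-1\big)\,\ell_{\psi'}\big(\chi(b)\,D_{\lambda_1}\cdots D_{\lambda_d}(1)\big).
\end{equation}

\subsection{The Petersson product}

\begin{proposition}\label{prop:pet}
We have $\ell_{\psi'}=0$ unless $\psi'=\psi^{\pm1}$. Moreover,
\[
\ell_{\psi^{-1}}(\e_1\wedge\dots\wedge\e_d)=C\cdot L_S^*(\psi),
\]
where $C\in\Z_{(p)}^\times$ is independent of $\psi$.
\end{proposition}
\begin{proof}
We ignore signs and powers of $2$ which are independent of $\psi$. The value on $\e_1\wedge\dots\wedge\e_d$ is $D_F^{-1/2}$ times a Petersson product. By the Rankin--Selberg method and Siegel's volume formula, it equals
\begin{equation}\label{eq:RS}
D_F^{-1/2}\cdot(\Nm\fr^2-1)\,\pi^{-d}D_F^{3/2}\zeta_F(2)\cdot(4\pi)^{-d}\,\delta.
\end{equation}
Here $\delta$ is the density, for Lebesgue measure in $t$, of the products of the $t$th Fourier coefficients. It is defined by the residue at $s=1$ of their Dirichlet series.

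By \eqref{eq:theta} with $a=-1$ and $b=1$, this product of coefficients is
\[
\sum_{N(x)=t}\ \frac1{|G|}\sum_{h'\in G}\psi\psi'(h')\,\mathcal W(h'^{-1}x),\qquad\mathcal W(x)=w\sum_{h\in\widehat K^1/\mathcal U}\chi(h)\,\phi(h^{-1}x,x).
\]
The integer $w=|K^1\cap\mathcal U|$ counts roots of unity of $K$, so it is prime to $p$. The Dirichlet series is a sum of Euler products, indexed by Hecke characters $\kappa$ which are inverse to $\psi\psi'$ on $\widehat K^1$. Near $s=1$, each has the polar behavior of $L(s,\kappa)L(s,\kappa\psi)$, where $\psi$ is now the ring class character. A pole requires $\kappa=1$ or $\kappa=\psi^{-1}$, that is, $\psi'=\psi^{-1}$ or $\psi'=\psi$. These cases are distinct. In the first, comparison with $\zeta_K$ gives
\[
\delta=\frac{(2\pi)^d}{D_K^{1/2}}\cdot\frac w{\vol(\widehat\O_{\mathfrak c}^\times)}\sum_\fa n_\fa\prod_v\int_{K_v^1}\chi(h)\vol\{x:(h^{-1}x,x)\in\End(\fa_v)\}\,dh.
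\]
Here $\O_{K,v}$, $\O_{K,v}^\times$, and $\O_{F,v}^\times$ have volume one, $dh$ is the quotient measure, and the Euler product is defined by analytic continuation.

Write $h^{-1}=-k/\overline k$ with $k$ primitive in $\fa_v$. The endomorphism $(h^{-1}x,x)$ is $k'\mapsto x(k'\overline k-k\overline{k'})/\overline k$. So the volume is $|k|/(|\mathfrak d_{K/F}|_v\vol\fa_v)$, with the normalized absolute value of $K_v$. In terms of Tate's zeta integral, the local factor is therefore
\[
\chi_v(-1)\,|\mathfrak d_{K/F}|_v^{-1}\,\zeta_{F,v}(2)^{-1}\,Z_v(1_{\fa_v}/\vol\fa_v,\ \psi^{-1},\ 1).
\]
We have $\prod_v\chi_v(-1)=1$ and $\prod_v|\mathfrak d_{K/F}|_v^{-1}=D_K/D_F^2$. For the product $Z$ over the finite places, Tate's functional equation reads
\[
Z(1_\fa/\vol\fa,\psi^{-1},1)=(2\pi)^dD_K^{-1/2}\lim_{s\to0}s^{-d}Z(1_{\fa^\vee},\psi,s).
\]
By our choice of lattices, $\sum n_\fa Z(1_{\fa^\vee},\psi,s)=\vol(\widehat\O_{\mathfrak c}^\times)L_S(s,\psi)$. Also $L_S(s,\psi)=L_S(s,\psi^{-1})$, since $S$ is stable under complex conjugation. Hence
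\[
\delta=w\,(2\pi)^{2d}D_F^{-2}\zeta_F(2)^{-1}L_S^*(\psi).
\]
By \eqref{eq:RS}, $C$ is $w(\Nm\fr^2-1)/D_F$ up to sign and a power of $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
In \eqref{eq:fourier}, the term $\psi'=\psi$ has coefficient zero. By \eqref{eq:top} and Proposition~\ref{prop:pet},
\begin{equation}\label{eq:final}
\psi(\beta)=\pm2^dC\,(\psi(\sigma)^{-2}-1)\,L_S^*(\psi)\,\frac{\det(\log_{\lambda_k}u_i)}{\det(\log|u_i|_{w_j})}.
\end{equation}
The constant $\pm2^dC$ is a $p$-adic unit independent of $\psi$. Dividing $\beta$ by it proves Theorem~\ref{thm:tame}, and with it Theorem~\ref{thm:A}.
\end{proof}

\end{document}
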